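\documentclass[reqno,10pt]{amsart}
\usepackage{amssymb,amsmath,enumitem,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{conjecture}{Conjecture}[section]
\newtheorem{ltheorem}{Theorem}
\renewcommand{\theltheorem}{\Alph{ltheorem}}
\numberwithin{equation}{section}

\def\C{\mathbb{C}}
\def\bP{\mathbf{P}}
\def\cF{\mathcal{F}}
\def\dist{\operatorname{dist}}
\def\Id{\operatorname{Id}}
\newcommand{\norm}[1]{\lVert #1\rVert}

\begin{document}

\title[Continuity of Lyapunov exponents in every dimension]
{Smooth cocycles bunched along one foliation have continuous extremal Lyapunov exponents in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{Lyapunov exponents, linear cocycles, Anosov diffeomorphisms, expanding maps}
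\subjclass[2020]{Primary: 37H15; Secondary: 37D20, 37D25}

\begin{abstract}
We prove that, for every $d$, the extremal Lyapunov exponents of a smooth $GL(d,\C)$-valued cocycle over a transitive Anosov diffeomorphism vary continuously, provided the cocycle is fiber-bunched along one of the two invariant foliations. No irreducibility is assumed. Over expanding maps no bunching is needed, and the whole spectrum is continuous. As an application, all Lyapunov exponents are continuous in the $C^\infty$ topology at every volume preserving Anosov diffeomorphism of codimension one.
\end{abstract}

\maketitle

\section{Introduction}

A map $f\colon M\to M$ and a function $A\colon M\to GL(d,\C)$ generate a \emph{linear cocycle}, namely the family of products
\[
A^n(x)=A(f^{n-1}(x))\cdots A(f(x))A(x).
\]
The growth rates of these products, for points typical of an invariant measure, are the \emph{Lyapunov exponents}. They are defined by limits, and it is a basic problem to decide when they depend continuously on the data.

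They often do not. Bochi \cite{Boc} showed that discontinuity is common in the $C^0$ topology, and Bochi and Viana \cite{BoV} did the same for the derivative of volume preserving $C^1$ diffeomorphisms. Bocker and Viana \cite{BV} and Butler \cite{But} found discontinuities among H\"older cocycles over shifts. Over circle rotations, Wang and You \cite{WY} found them in the $C^\infty$ topology.

For independent random matrices, continuity was proved by Furstenberg and Kifer \cite{FK} under an irreducibility assumption, by Bocker and Viana \cite{BV} for $d=2$, and by Avila, Eskin and Viana \cite{AEV} for every $d$. For cocycles that are not locally constant, the published results that we know either impose a generic condition or require $d=2$. Backes, Brown and Butler \cite{BBB} proved a conjecture of Viana \cite{Via}: the exponents of two-dimensional \emph{fiber-bunched} cocycles over hyperbolic systems are continuous. Freijo and Marin \cite{FM} weakened the bunching to a non-uniform condition along one foliation. Backes, Poletti and S\'anchez \cite{BPS} proved that fiber-bunched $SL(2,\mathbb R)$-cocycles with non-zero exponents form an open set over accessible, center-bunched, volume preserving partially hyperbolic maps, and they conjectured continuity there.

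Two restrictions run through this work: the dimension is two, and some bunching is required along both foliations. In this note we keep the base uniformly hyperbolic and show that, for smooth cocycles, one can remove the first restriction and half of the second. Precise definitions are in Section \ref{s.statements}.

\begin{theorem}
Let $A$ be a smooth cocycle of any dimension over a transitive Anosov diffeomorphism. If $A$ is fiber-bunched along one of the two invariant foliations, then its largest and smallest Lyapunov exponents vary continuously.
\end{theorem}

In two natural situations the remaining hypothesis holds automatically, for the cocycle and for all of its exterior powers.

\begin{theorem}
All Lyapunov exponents of smooth cocycles over smooth expanding maps vary continuously. So do all Lyapunov exponents of volume preserving Anosov diffeomorphisms of codimension one, in the $C^\infty$ topology.
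\end{theorem}

Here is the idea. If the top exponent drops under perturbation, then vectors spend a definite fraction of their time near an invariant subbundle $E$ of slow growth. They arrive there rarely and stay for long. Suppose the same is true of $j$-dimensional planes. A second moment estimate shows that a new plane often arrives while an older one, with an independent past, is still there. The two planes start far apart, and the angle between them cannot keep growing. This forces a $(j+1)$-dimensional plane to be trapped as well. After finitely many steps the trapped plane does not fit in $E$.

The bundle $E$ is the analogue of the \emph{equator} of \cite{FK,AEV}, and the strategy of climbing through the Grassmannians is due to Avila, Eskin and Viana \cite{AEV}. They carry it out with Margulis functions, which extend the energy method of \cite{BV,BBB}; we count pairs instead. The use of many derivatives to beat a given expansion rate goes back to Yomdin \cite{Yom}. It also underlies the results of \cite{BCS,BLT}, which derive continuity of the sum of the positive exponents of a diffeomorphism from continuity of entropy. For Anosov maps that sum is continuous for elementary reasons, and the difficulty lies in the individual exponents.

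\section{Statements}\label{s.statements}

Throughout, $M$ is a compact connected manifold and \emph{smooth} means $C^\infty$.

\subsection{Lyapunov exponents}
Let $\mu$ be an ergodic $f$-invariant probability and let $A$ be continuous. The exponents $\lambda_1\ge\dots\ge\lambda_d$ of $(A,\mu)$ are determined by
\[
\lambda_1+\dots+\lambda_j=\lim_{n\to\infty}\frac1n\int\log\norm{\wedge^jA^n}\,d\mu .
\]
The limit is also an infimum, so these sums are upper semicontinuous. For $j=d$ the sum equals $\int\log|\det A|\,d\mu$, which is continuous.

\subsection{Base dynamics}
The map $f$ is either a smooth expanding map or a smooth transitive Anosov diffeomorphism, with splitting $TM=E^s\oplus E^u$. An Anosov diffeomorphism has \emph{codimension one} if one of the two bundles is a line bundle; it is then transitive \cite{New}. The measure $\mu$ is the equilibrium state of a H\"older potential $\varphi$, see \cite{Bow}.

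We say that a quantity is \emph{continuous at} $(f,\varphi,A)$ if it converges whenever $f_k\to f$ and $A_k\to A$ in the $C^\infty$ topology, and $\varphi_k\to\varphi$ uniformly with bounded H\"older norms for some exponent. This covers the measures of maximal entropy and the SRB measures of the $f_k$, and in particular invariant volumes.

\subsection{One-sided bunching}
A cocycle over an Anosov diffeomorphism is \emph{$s$-bunched} if there is $n\ge1$ such that
\[
\norm{A^n(x)}\,\norm{A^n(x)^{-1}}\,\norm{Df^n|E^s_x}<1\quad\text{for every }x\in M.
\]
It is \emph{$u$-bunched} if the inverse cocycle is $s$-bunched over $f^{-1}$. A fiber-bunched cocycle satisfies both conditions. An $s$-bunched cocycle need not have unstable holonomies.

\subsection{Main results}

\begin{ltheorem}\label{teoA}
Let $f$ be a smooth transitive Anosov diffeomorphism, $\varphi$ a H\"older potential and $A\colon M\to GL(d,\C)$ a smooth map, where $d$ is arbitrary. If $A$ is $s$-bunched or $u$-bunched, then $\lambda_1$ and $\lambda_d$ are continuous at $(f,\varphi,A)$.
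\end{ltheorem}

It follows that $\lambda_1+\dots+\lambda_j$ is continuous whenever $\wedge^jA$ is $s$-bunched or $u$-bunched. For $d\le3$ the hypothesis on $A$ alone gives the whole spectrum. In every dimension, $\lambda_1>\lambda_d$ is an open condition among these cocycles.

\begin{ltheorem}\label{teoB}
Let $f$ be a smooth expanding map and $\varphi$ a H\"older potential. For every $d$ and every smooth $A\colon M\to GL(d,\C)$, all Lyapunov exponents are continuous at $(f,\varphi,A)$. The exponents of the derivative cocycle $Df$ are also continuous at $(f,\varphi)$.
\end{ltheorem}

\begin{ltheorem}\label{teoC}
Let $f$ be a smooth volume preserving Anosov diffeomorphism of codimension one, on a manifold of any dimension, and let $\varphi$ be a H\"older potential. Then all Lyapunov exponents of $Df$ are continuous at $(f,\varphi)$.
\end{ltheorem}

In the $C^1$ topology, by contrast, the volume exponents are continuous only where the Oseledets splitting is dominated or trivial \cite{BoV}. Some assumption on the base is also needed in Theorem \ref{teoA}: the example in \cite[Theorem B]{BPS} is a smooth fiber-bunched discontinuity point over a partially hyperbolic map that is not accessible. Our proof uses a Markov partition and does not cover the accessible case, which we leave open.

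\begin{conjecture}
For every $d$, the extremal exponents of smooth fiber-bunched $GL(d,\C)$-cocycles over an accessible, center-bunched, volume preserving partially hyperbolic diffeomorphism vary continuously.
\end{conjecture}

\section{Preliminary results}

\subsection{A symbolic model}\label{ss.model}
Let $\sigma\colon\Sigma\to\Sigma$ be a topologically mixing two-sided subshift of finite type. The \emph{past} and \emph{future} of $x$ are $x^-=(x_i)_{i\le0}$ and $x^+=(x_i)_{i\ge0}$. Let $W(x)=W(x^-)$ be the set of points with the same past as $x$. For a positive function $\alpha$ we write $\alpha^n(x)=\prod_{i=0}^{n-1}\alpha(\sigma^ix)$.

Let $B$ be a closed Euclidean ball. For a map $\phi$ on $B$, let $\norm{\phi}_q$ be the largest supremum norm of its derivatives of order at most $q$. We write $\phi\in C^q$ if its derivatives of order $q-1$ are Lipschitz. With this convention the unit ball of $C^q$ is compact in the uniform topology, and $\norm{\cdot}_{q-1}$ is continuous on it.

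A \emph{model} consists of the following data, indexed by $k\in\mathbb N\cup\{\infty\}$. We omit the index $\infty$.
\begin{enumerate}[label=(M\arabic*),leftmargin=*]
\item Ergodic, fully supported probabilities $\mu_k\to\mu$ such that $\mu_k=\psi_k\cdot(\mu_k^-\times\mu_k^+)$ on each cylinder $\{x_0=i\}$. Here $\mu^\pm_k$ are the marginals, the $\psi_k$ are positive and continuous, and $\psi_k\to\psi$ uniformly. Thus the conditional measure $\mu_{k,p}=\psi_k(p,\cdot)\mu_k^+$ on $W(p)$ is defined for every past $p$, and is continuous in $(k,p)$.

\item Points $t_k(x)\in B$, smooth embeddings $h_{k,x}\colon B\to B$ and smooth maps $a_{k,x}\colon B\to GL(d,\C)$, all continuous in $(k,x)$, the last two in the $C^\infty$ topology. The maps $h_{k,x}$ and $a_{k,x}$ depend only on $(\sigma x)^-$, and $t_k(x)=h_{k,x}(t_k(\sigma x))$. Each set $t(W(x))$ has non-empty interior. We put
\[
A_k(x)=a_{k,x}(t_k(\sigma x)),\qquad L_{k,x}\phi=a_{k,x}\cdot(\phi\circ h_{k,x}).
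\]

\item An integer $r\ge1$ and positive functions $\alpha,\beta,\nu$ of $(x_0,x_1)$ with $\alpha\beta\nu\le\theta<1$, such that for all $k$, $x$, $q\le r+d$ and matrix-valued $\phi$,
\[
\norm{\phi\circ h_{k,x}}_q\le\norm\phi_q,\quad
\norm{L_{k,x}\phi}_q\le\alpha(x)\norm\phi_q,\quad
\norm{(\phi\circ h_{k,x})a_{k,x}^{-1}}_q\le\beta(x)\norm\phi_q .
\]
Moreover $\rho=\sup\norm{Dh_{k,x}}\le1/2$, and $K^{2d}\rho^r\le1/4$ for some $K>1$ that bounds $\alpha$ and $\beta$.

\item A constant $C$ such that, if $x^+=y^+$ and $n\ge0$, then
\[
|t_k(\sigma^nx)-t_k(\sigma^ny)|+\norm{h_{k,\sigma^nx}-h_{k,\sigma^ny}}_{r+d}+\norm{a_{k,\sigma^nx}-a_{k,\sigma^ny}}_{r+d}\le C\nu^n(x).
\]
\end{enumerate}

\begin{theorem}\label{t.model}
In every model, $\lambda_1(A_k,\mu_k)\to\lambda_1(A,\mu)$.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{teoA}, assuming Theorem \ref{t.model}]
Passing to the inverse cocycle, or to the inverse transpose, exchanges $\lambda_1$ with $-\lambda_d$. So it suffices to treat $\lambda_1$ for an $s$-bunched $A$. We build a model for a power of $f$.

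Fix a Markov partition with small rectangles. By structural stability it gives codings $\pi_k\colon\Sigma\to M$ of the $f_k$, which are uniformly H\"older and converge uniformly. Around each rectangle fix a smooth chart $B\times B'$, containing the rectangle in its interior, in which the local unstable manifolds of its points are graphs over $B$. The graph through $\pi_k(x)$ depends only on $x^-$, and is continuous in $(k,x)$ in the $C^\infty$ topology. Let $t_k(x)$ be the $B$-coordinate of $\pi_k(x)$. Rectangles are closures of their interiors, so $t(W(x))$ has interior.

After passing to a power, we may assume that the bunching inequality holds for $n=1$, with a margin larger than the distortion of the charts. Choose $K_0>1$ and $\rho_0<1$ with $\norm{A^{\pm1}}<K_0$ and $\norm{Df^{-1}|E^u}<\rho_0$. Then choose $r$ with $K_0^{2d}\rho_0^r<1$.

For large $N$, the map $f_k^{-N}$ sends the graph of $\sigma^Nx$ into the graph of $x$. Let $h_{k,x}$ be this map in coordinates, and let $a_{k,x}$ be $A_k^N\circ f_k^{-N}$ on the graph. The derivatives of $h_{k,x}$ of each fixed positive order are $O(\rho_0^N)$. By the Leibniz rule, the last two operator norms in (M3) are at most a polynomial in $N$ times the supremum of $\prod\norm{A_k}$, respectively $\prod\norm{A_k^{-1}}$, over the relevant orbit segments.

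The graph transform acts on the difference of two graphs by an operator of the same form. Its matrices are close to the action of $Df_k$ on $TM/E^u$. Its norm on $C^{r+d+1}$ therefore has a similar bound, with $\prod\norm{Df_k|E^s}$ as the product. Since $h_{k,x}$ and $a_{k,x}$ depend smoothly on the graphs, and $t_k$ is Lipschitz along stable leaves, this gives (M4).

Orbit segments with the same itinerary $x_0,\dots,x_N$ give the same products up to a factor $e^{o(N)}$. So these three bounds define functions $\alpha,\beta,\nu$ of the itinerary, and (M3) holds if $N$ and then $k$ are large. Finally, recode $\sigma^N$ by blocks of length $N$. The lifted potentials converge in some H\"older norm, so the lifted equilibrium states satisfy (M1) by \cite[Section 3]{BBB}.
\end{proof}

From now on we fix a model. The symbols $\lambda_i$ denote the exponents of $(A,\mu)$.

\subsection{Holonomies and the equator}
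By (M3) and (M4), the \emph{stable holonomies}
\[
H_k(x,y)=\lim_{n\to\infty}A_k^n(y)^{-1}A_k^n(x),\qquad x^+=y^+,
\]
exist as uniform limits, and so are continuous in $(k,x,y)$. For every $x$ let
\[
F(x)=\Big\{v\in\C^d:\ \limsup_n\tfrac1n\log|A^n(x)v|<\lambda_1\Big\}.
\]
These subspaces are invariant under $A$ and $H$. By the theorem of Oseledets, for $\mu^+$-almost every future and every past, $F(x)\ne\C^d$ and
\begin{equation}\label{e.osel}
\lim_n\tfrac1n\log\dist\big(A^n(x)v,F(\sigma^nx)\big)=\lim_n\tfrac1n\log|A^n(x)v|=\lambda_1\quad\text{for }v\notin F(x).
\end{equation}

Let $E(x)$ be the set of values at $x$ of the continuous maps $v$, defined near $x$ in $W(x)$, such that $v(y)\in F(y)$ for $\mu_{x^-}$-almost every $y$. We call $E$ the \emph{equator}.

\begin{lemma}\label{l.equator}
$E$ is a continuous subbundle of $\Sigma\times\C^d$, invariant under $A$ and $H$. For $\mu^+$-almost every future and every past, $E(x)\subset F(x)$. In particular $\dim E<d$ and, if $E\neq0$, the top exponent $\lambda_E$ of $A|E$ is smaller than $\lambda_1$.
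\end{lemma}

\begin{proof}
The shift and the change of past are local homeomorphisms between the sets $W(\cdot)$, and they preserve null sets. This gives the invariance. Hence $\dim E$ is a shift-invariant, lower semicontinuous function of $x^+$. It is maximal on some cylinder. Every future is an iterate of a point of that cylinder, so $\dim E$ is constant. Therefore $E$ is locally spanned by finitely many of the maps $v$, extended by holonomy. The other claims follow.
\end{proof}

For a subspace $U$ we put $\dist(U,E)=\max\{\dist(v,E):v\in U,\ |v|=1\}$. It vanishes exactly when $U\subset E$.

\subsection{Frames}
We will need to move smooth sections from one unstable manifold to another. The result is only a pseudo-orbit of the operators $L$, so we work with pseudo-orbits from the start.

Fix $k$, a past $p$ and $1\le q\le r+d$. A \emph{$(q,C)$-frame} over $p$, with $j$ columns, is a family of maps $\Phi_n\in C^q(B,\C^{d\times j})$, $n\ge0$, which depend on $x\in W(p)$ only through $x_1,\dots,x_n$ and satisfy
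\[
\norm{\Phi_0}_q\le C,\qquad \norm{R_n}_q\le C(\alpha\nu)^n(x),\quad\text{where } R_n=\Phi_n-L_{k,\sigma^{n-1}x}\Phi_{n-1}.
\]
In this subsection, the constants in $\lesssim$ and $O(\cdot)$ depend only on $C$ and the model.

Let $a^{(n)}=L_{k,\sigma^{n-1}x}\cdots L_{k,x}\Id$ and $\Psi_n=(a^{(n)})^{-1}\Phi_n$. By (M3),
\[
\norm{\Phi_n}_q\lesssim\alpha^n(x),\qquad \norm{(a^{(n)})^{-1}}_q\le\beta^n(x),\qquad \norm{\Psi_n-\Psi_{n-1}\circ h_{k,\sigma^{n-1}x}}_q\lesssim\theta^n .
\]
So the $\Psi_n$ are bounded in $C^q$, their Lipschitz constants tend to zero, and they converge uniformly on $B$ to the constant matrix
\[
\Phi(x)=\lim_{n\to\infty}A_k^n(x)^{-1}\Phi_n(t_k(\sigma^nx)),
\]
which we call the \emph{trace} of the frame. The rate of convergence depends only on $C$. Hence the traces of $(q,C)$-frames are equicontinuous. Summing the tail of the series gives
\begin{equation}\label{e.tail}
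\big|A_k^n(x)\Phi(x)-\Phi_n(t_k(\sigma^nx))\big|\lesssim(\alpha\nu)^n(x).
\end{equation}
Dropping the first $n$ terms gives a frame over $(\sigma^nx)^-$, with trace $A_k^n\Phi$ and a constant that depends on $n$. We call this \emph{shifting} the frame.

The frame is \emph{non-degenerate} if $|\wedge^j\Phi(x)|\ge1/C$ on $W(p)$. In that case we put
\[
U_n(x)=A_k^n(x)\operatorname{span}\Phi(x),\qquad \omega_n=\wedge^j\Phi_n\colon B\to\wedge^j\C^d .
\]

\begin{lemma}\label{l.frames}
Let $(\Phi_n)$ be a $(q,C)$-frame over $p$.
\begin{enumerate}[label=\textup{(\alph*)},leftmargin=*]
\item Let $q\ge2$ and let $p'$ be a past with the same last symbol as $p$. Then $(\Phi_n)$ is a $(q-1,O(1))$-frame over $p'$. Its trace at $y\in W(p')$ is $H_k(x,y)\Phi(x)$, where $x\in W(p)$ and $x^+=y^+$.
\item If the frame is non-degenerate, there is $n_0=n_0(C)$ such that for $n\ge n_0$ the map $\omega_n$ has no zeros, and
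\[
\Phi_{n+1}=(\Id+e_n)L_{k,\sigma^nx}\Phi_n\quad\text{with }\norm{e_n}_q\lesssim\theta^n,
\]
\[
\Phi_n(t_k(\sigma^nx))=(\Id+O(\theta^n))A_k^n(x)\Phi(x).
\]
\item If the frame is non-degenerate and $\delta>0$, there are $n_1$ and $C'$, depending only on $C$ and $\delta$, with the following property. If $n\ge n_1$ and $\min_B|\omega_n|\ge\delta\norm{\omega_n}_q$, then there is a non-degenerate $(q,C')$-frame over $(\sigma^nx)^-$ whose trace at each point $\sigma^ny\in W(\sigma^nx)$ spans $U_n(y)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) By (M4),
\[
\norm{(L_{k,\sigma^nx}-L_{k,\sigma^ny})\Phi_n}_{q-1}\lesssim\nu^n(x)\norm{\Phi_n}_q\lesssim(\alpha\nu)^n(x).
\]
This proves the first claim. Similarly, the values of $\Phi_n$ at $t_k(\sigma^nx)$ and $t_k(\sigma^ny)$ differ by $O((\alpha\nu)^n(x))$. The difference still tends to zero after multiplication by $A_k^n(y)^{-1}$, which gives the trace.

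(b) For large $n$, the map $\Psi_n$ is uniformly close to $\Phi(x)$. So it has a left inverse $\Psi_n^+$ with $\norm{\Psi_n^+}_q\lesssim1$. Then $(\Psi_n^+\circ h_{k,\sigma^nx})(a^{(n+1)})^{-1}$ is a left inverse of $L_{k,\sigma^nx}\Phi_n$, of norm $O(\beta^{n+1}(x))$. Let $e_n$ be $R_{n+1}$ times this left inverse. The last formula follows in the same way from \eqref{e.tail}.

(c) The orthogonal projection onto the plane defined by $\omega_n$ is bounded in $C^q$ in terms of $\delta$. Such fields of projections form a precompact set in $C^0$, and $B$ is contractible. Projecting one of finitely many smooth matrix functions, we obtain $\Theta\colon B\to\C^{d\times j}$ that spans this plane, with $\norm\Theta_q$ and $1/|\wedge^j\Theta|$ bounded in terms of $\delta$.

Write $\Theta=\Phi_nG$, where $G=\Psi_n^+(a^{(n)})^{-1}\Theta$. Up to a factor that depends on $C$ and $\delta$, we have $\norm G_q\le\beta^n(x)$. For $y$ as in the statement, put
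\[
\Phi'_i=\Phi_{n+i}\cdot\big(G\circ h_{k,\sigma^ny}\circ\dots\circ h_{k,\sigma^{n+i-1}y}\big).
\]
Up to the same kind of factor, the errors of this family are at most $\theta^n(\alpha\nu)^i(\sigma^ny)$. So it is a frame. Its trace is $A_k^n(y)\Phi(y)G(t_k(\sigma^ny))$. By \eqref{e.tail}, this is as close to $\Theta(t_k(\sigma^ny))$ as we like once $n$ is large.
\end{proof}

\section{Proof of the main result}

We prove Theorem \ref{t.model}. By upper semicontinuity, it suffices to rule out that
\begin{equation}\label{e.drop}
\lambda_1(A_k,\mu_k)\to\lambda'<\lambda_1
\end{equation}
along a subsequence. We pass to further subsequences without comment.

\subsection{Populations}
A \emph{population of dimension $j$} consists of a constant $C$, finite measure spaces $(\Omega_k,\vartheta_k)$ for large $k$, and the following objects, which depend measurably on $\xi\in\Omega_k$.
\begin{itemize}[leftmargin=*]
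\item A \emph{seed}. This is a non-degenerate $(r+d-j,C)$-frame with $j$ columns over some past $p_\xi$, such that $\dist(U_0(x),E(x))\ge1/C$ for every $x\in W(p_\xi)$.
\item A \emph{lifetime} $\zeta_\xi\colon W(p_\xi)\to\{1,2,\dots,\infty\}$ such that the event $\{\zeta_\xi>n\}$ depends only on $x_1,\dots,x_n$.
\end{itemize}
A \emph{state} is a triple $(\xi,x,n)$ with $x\in W(p_\xi)$ and $0\le n<\zeta_\xi(x)$. We call $n$ its \emph{age}. Let $m_k$ be the measure on states given by $d\vartheta_k(\xi)\,d\mu_{k,p_\xi}(x)$ and counting measure in $n$. We require the total mass of $m_k$ to converge to a finite number $\mathbf m$. A set of states is \emph{adapted} if membership depends only on $\xi$, $n$ and $x_1,\dots,x_n$.

We attach two more numbers to a population. The \emph{young mass} is
\[
\upsilon=\lim_{n\to\infty}\lim_{k\to\infty}m_k\{\text{age}\le n\}.
\]
The \emph{slow mass} $b$ is the measure of $\{(y,U):U\subset E(y)\}$ for the limit of the images of $m_k$ under $(\xi,x,n)\mapsto(\sigma^nx,U_n(x))$.

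Seeds are far from $E$, the bundle $E$ is $A$-invariant, and $A_k\to A$. So states of bounded age stay away from $E$. They do not contribute to $b$, and $b+\upsilon\le\mathbf m$.

We will prove the following statement by induction on $j$.
\begin{enumerate}[label=($\mathrm H_j$),leftmargin=*]
\item For every $\eta>0$ there is a population of dimension $j$ with $\mathbf m=1$ and $b\ge1-\eta$.
\end{enumerate}
It is clearly false for $j>\dim E$.

\subsection{The limit of a population}\label{ss.limit}
Fix a population of dimension $j$ and let $q=r+d-j$. Choose $n_k\to\infty$ so slowly that $m_k\{\text{age}\le n_k\}\to\upsilon$. Then $m_k\{n_k/2\le\text{age}\le n_k\}\to0$. Since $m_k\{\text{age}=n\}$ is non-increasing in $n$,
\begin{equation}\label{e.births}
n_k\,m_k\{\text{age}=n_k\}\to0 .
\end{equation}
Call a state \emph{old} if its age is at least $n_k$. For each old state $(\xi,x,n)$, record the point $\sigma^nx$ and the sequences
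\[
w_i=\frac{\omega_{n+i}}{\norm{\omega_{n+i}}_q},\qquad c_i=\frac{\norm{\omega_{n+i+1}}_q}{\norm{\omega_{n+i}}_q},\qquad U_{n+i}(x),\qquad i\in\mathbb Z,
\]
with arbitrary values when $n+i<n_0$. These lie in a compact space.

Let $\bP$ be a weak limit of the images of $m_k$, restricted to old states. We denote its coordinates by $x$, $w_i$, $c_i$, $U_i$. It has mass $\mathbf m-\upsilon$, and $\bP\{U_0\subset E(x)\}=b$. By \eqref{e.births} it is invariant under the shift of all coordinates.

Let $\cF_i$ be the $\sigma$-algebra generated by the $x_l$ and $w_l$ with $l\le i$. Survival up to a given age does not depend on later symbols, and $\mu_{k,p}$ is continuous in $(k,p)$. Hence
\begin{equation}\label{e.markov}
\text{given $\cF_0$, the point $x$ has distribution $\mu_{x^-}$ on $W(x)$.}
\end{equation}
In particular, what holds for almost every future and every past holds $\bP$-almost surely.

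Let $\widehat L_xw=(\wedge^ja_x)(w\circ h_x)$ and $\varkappa=K^d\rho^r$. Only one term of $D^q\widehat L_xw$ contains $D^qw$, so
\[
\norm{\widehat L_xw}_q\le\varkappa\norm w_q+C_0\norm w_{q-1}
\]
for some constant $C_0$, and the same is true for every $k$. Together with Lemma \ref{l.frames}(b), this gives in the limit
\begin{equation}\label{e.relations}
\begin{gathered}
\widehat L_{\sigma^ix}w_i=c_iw_{i+1},\qquad c_i\le\varkappa+C_0\norm{w_i}_{q-1},\\
w_i(t(\sigma^ix))\in\wedge^jU_i,\qquad U_{i+1}=A(\sigma^ix)U_i .
\end{gathered}
\end{equation}
For a subspace $U$, let $g(x,U)$ be the logarithm of the norm of $\wedge^{\dim U}A(x)$ on the line $\wedge^{\dim U}U$. By (M3),
\begin{equation}\label{e.g}
d\log K\ge g\ge-d\log K\ge\log\varkappa+\log4 .
\end{equation}

The next lemma says that planes are smooth along unstable manifolds in the limit, and that the past decides whether they are in the equator.

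\begin{lemma}\label{l.limit}
$\bP$-almost surely, $w_0$ has no zeros in $B$. Moreover, if $\widehat U(y)$ denotes the plane defined by $w_0(t(y))$, then one of the following holds:
\begin{enumerate}[label=\textup{(\roman*)},leftmargin=*]
\item $\widehat U(y)\subset E(y)$ for every $y\in W(x)$;
\item $U_0\not\subset F(x)$, and $\widehat U(y)\not\subset E(y)$ for every $y\in W(x)$.
\end{enumerate}
\end{lemma}

\begin{proof}
\emph{Step 1: the norms do not decay too fast.} Along one life, the sum of $\log c_0$ over the old states is $\log\norm{\omega_\zeta}_q-\log\norm{\omega_{n_k}}_q$. By Lemma \ref{l.frames}(b),
\[
\log\norm{\omega_\zeta}_q\ge\log|\wedge^j(A_k^\zeta(x)\Phi(x))|-O(1),\qquad \log\norm{\omega_{n_k}}_q\le O(n_k).
\]
So the sum of $\log c_0-g$, with $g$ computed for $A_k$, is at least $-O(n_k)$. Integrate and use \eqref{e.births}. Since $\log c_0$ is upper semicontinuous and bounded above, we get
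\begin{equation}\label{e.logc}
\int\big(\log c_0-g(x,U_0)\big)\,d\bP\ge0 .
\end{equation}
In particular $\log c_0$ is integrable, and $c_i>0$ almost surely.

\emph{Step 2: invariant events are decided by the past.} Let $Z$ be a shift-invariant event that depends only on $x$ and the $w_i$. The $L^1$ norm of $\bP(Z\mid\cF_i)-1_Z$ is independent of $i$ by invariance. It tends to zero as $i\to\infty$ by the martingale theorem. Hence $Z\in\cF_0$ up to a null set.

\emph{Step 3: $w_0(t(x))\ne0$.} The event $Z=\{w_0(t(x))=0\}$ is invariant by \eqref{e.relations}. On $Z$, Step 2 and \eqref{e.markov} show that $w_0$ vanishes on $t(W(x))$, and hence on an open set.

Let $h^{(n)}=h_{\sigma^{-n}x}\circ\dots\circ h_{\sigma^{-1}x}$. Then $w_{-n}$ vanishes on an open subset of $h^{(n)}(B)$, a set of diameter $O(\rho^n)$. Since $\norm{w_{-n}}_q\le1$, Taylor's formula gives $|w_{-n}|=O(\rho^{rn})$ on $h^{(n)}(B)$. Applying \eqref{e.relations} $n$ times,
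\[
\sup_B|w_0|=O\Big(\frac{\varkappa^n}{c_{-1}\cdots c_{-n}}\Big).
\]
Suppose that, at a typical point of $Z$, the Birkhoff average of $\log c_0$ exceeds $\log\varkappa$. Then all the $w_i$ vanish identically, and \eqref{e.relations} gives $c_i\le\varkappa$ for all $i$. This is a contradiction. So the average is at most $\log\varkappa$ on $Z$, and by \eqref{e.g},
\[
\int_Z(\log c_0-g)\,d\bP\le-\bP(Z)\log4 .
\]
Outside $Z$ we have $\log c_0-g=\log|w_0(t(x))|-\log|w_1(t(\sigma x))|$. An integrable coboundary has zero integral. Comparing with \eqref{e.logc}, we get $\bP(Z)=0$.

\emph{Step 4: conclusion.} By recurrence, almost surely there is $\delta>0$ such that $|w_{-n}(t(\sigma^{-n}x))|\ge\delta$ for infinitely many $n$. Since $w_{-n}$ is $1$-Lipschitz, it has no zeros on $h^{(n)}(B)$ for large such $n$. Hence $w_0$ has no zeros on $B$.

The event $Y=\{U_0\subset F(x)\}$ is invariant, so Step 2 applies to it. On $Y$, \eqref{e.markov} gives $\widehat U(y)\subset F(y)$ for almost every $y\in W(x)$. As $\widehat U$ is continuous, (i) follows from the definition of $E$.

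Outside $Y$ we have $U_0\not\subset E(x)$, by Lemma \ref{l.equator}. By recurrence, for some $\delta>0$ and infinitely many $n$, both $|w_{-n}(t(\sigma^{-n}x))|$ and $\dist(U_{-n},E(\sigma^{-n}x))$ exceed $\delta$. For large such $n$, uniform continuity shows that the plane defined by $w_{-n}\circ t$ is not contained in $E$ at any point of $\sigma^{-n}W(x)$. Pushing forward gives (ii).
\end{proof}

Given $\delta>0$, call a state $(\xi,x,n)$ \emph{tame} if $n\ge n_1(C,\delta)$ and $\min_B|\omega_n|>\delta\norm{\omega_n}_q$. Consider the distances $\dist(U_n(y),E(\sigma^ny))$ as $\sigma^ny$ ranges over $W(\sigma^nx)$. A tame state is \emph{far} if all of them exceed $\delta$. It is \emph{$\varepsilon$-near} if all of them are smaller than $\varepsilon$. These sets of states are adapted.

\begin{corollary}\label{c.nearfar}
For every $\eta>0$ there is $\delta>0$ such that, for every $\varepsilon>0$ and all large $k$,
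\[
m_k\{\text{far}\}\ge\mathbf m-\upsilon-b-\eta,\qquad m_k\{\varepsilon\text{-near}\}\ge b-\eta .
\]
\end{corollary}

\begin{proof}
Alternatives (i) and (ii) have $\bP$-measure $b$ and $\mathbf m-\upsilon-b$. The minimum of $|w|$ is continuous in $w$. Where it is positive, the minimum and maximum of $\dist(\widehat U(y),E(y))$ over $W(x)$ are continuous in $(x,w)$. For old states, Lemma \ref{l.frames}(b) allows us to replace $U_n$ by the plane defined by $\omega_n$. Now apply weak convergence to the corresponding open sets.
\end{proof}

\begin{corollary}\label{c.purify}
Suppose that for every $\eta>0$ there is a population of dimension $j$ with $b>0$ and $\upsilon\le\eta b$. Then $(\mathrm H_j)$ holds.
\end{corollary}

\begin{proof}
Apply Corollary \ref{c.nearfar} with $\eta b$ in place of $\eta$, and delete the far states. Each life breaks into runs of consecutive states, which we regard as new lives.

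A run begins either at age zero or just after a far state. In the first case we keep the seed. In the second, we apply Lemma \ref{l.frames}(c) at the far state and shift by one step. This gives a seed for the same planes, with a constant independent of $k$. Since being far is adapted, the runs form a population.

The new population still has slow mass $b$, and its total mass is at most $b+\upsilon+\eta b\le(1+2\eta)b$. It remains to normalize.
\end{proof}

\subsection{Adding a dimension}

\begin{proposition}\label{p.step}
$(\mathrm H_j)$ implies $(\mathrm H_{j+1})$.
\end{proposition}

\begin{proof}
By $(\mathrm H_j)$ we have $j\le\dim E<d$. Take a small $\eta>0$ and a population of dimension $j$ with $b\ge1-\eta$, normalized so that each $m_k$ is a probability. Then $\upsilon\le\eta$. For large $k$ we have $\vartheta_k(\Omega_k)=m_k\{\text{age}=0\}\le2\eta$. Below, $c_*$ and $C_*$ denote positive constants that depend only on the model. In particular they do not depend on $\eta$.

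\emph{Step 1: counting pairs.} We plant every seed at every time along a single sequence $x\in\Sigma$. For $\xi\in\Omega_k$ such that $p_\xi$ ends with the symbol $x_{-n}$, let $x^{\xi,n}$ be the point with past $p_\xi$ and future $(\sigma^{-n}x)^+$. For a set $S$ of states, let
\[
N^S_n(x)=\vartheta_k\{\xi:(\xi,x^{\xi,n},n)\text{ is a state in }S\},\qquad N^S=\sum_{n\ge0}N_n^S .
\]
We omit $S$ when it is the set of all states. By (M1),
\begin{equation}\label{e.first}
c_*m_k(S)\le\int N^S\,d\mu_k\le C_*m_k(S).
\end{equation}

A \emph{pair} consists of $x$, an \emph{older} seed planted at time $-n'$, and a \emph{newer} seed planted at time $-n>-n'$, both alive at time $0$. Let $\Pi_k$ be the measure on pairs given by $\mu_k\times\vartheta_k\times\vartheta_k$ and counting measure in $(n,n')$. Since $N_n\le2\eta$, the Cauchy--Schwarz inequality and \eqref{e.first} give
\begin{equation}\label{e.second}
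2\,\Pi_k(\text{all pairs})=\int N^2\,d\mu_k-\sum_n\int N_n^2\,d\mu_k\ge c_*-C_*\eta .
\end{equation}

Next, let $S'$ be adapted and let $S$ be arbitrary. Then
\begin{equation}\label{e.indep}
\Pi_k\{\text{older in $S'$ at time $-n$, newer in $S$ at time $0$}\}\le C_*m_k(S')m_k(S).
\end{equation}
Indeed, the left side is at most $\sum_n\int N^{S'}(\sigma^{-n}x)N_n^S(x)\,d\mu_k$. The first factor depends only on the past of $\sigma^{-n}x$, and the second only on its future. So (M1) and \eqref{e.first} apply.

Taking $S'$ to be all states, we get $\int(N^S)^2\,d\mu_k\le C_*m_k(S)$ for every $S$. Therefore
\begin{equation}\label{e.either}
\Pi_k\{\text{older or newer in $S$ at time $0$}\}\le\int NN^S\,d\mu_k\le C_*\sqrt{m_k(S)} .
\end{equation}

\emph{Step 2: the new seeds.} Let $\delta$ be given by Corollary \ref{c.nearfar} for $\eta$, and let $\varepsilon>0$ be small, as specified below. Consider a pair whose older member is $\varepsilon$-near when the newer one is planted. Let $p$ be the past of the older member at that time.

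Lemma \ref{l.frames}(c) gives a non-degenerate frame $\Phi'$ over $p$ whose trace spans the older plane. Lemma \ref{l.frames}(a) turns the newer seed into a frame $\Phi''$ over $p$, at the cost of one derivative.

Recall that $H_k\to H$ and that $H$ preserves $E$. So for large $k$ and every $y\in W(p)$, some column of $\Phi''(y)$ is at distance at least $\varepsilon_0$ from $E(y)$, where $\varepsilon_0>0$ depends only on the constant $C$ of the population. If $\varepsilon$ is small enough in terms of $C$, this column is also at distance at least $\varepsilon_0/2$ from the span of $\Phi'(y)$. Traces are equicontinuous. So, after halving both bounds, we can choose the column as a function of $y_1,\dots,y_l$, with $l$ independent of $k$.

Append this column to $\Phi'$ and shift by $l$ steps. The result is a seed of dimension $j+1$, with a constant independent of $k$. We let it live for as long as both members of the pair are alive.

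This defines a population of dimension $j+1$. Its space of seeds consists of the older $\xi'$, the newer $\xi$, and the word read from the planting of $\xi'$ until $l$ steps after the planting of $\xi$. The measure on this space is $\vartheta_k\times\vartheta_k$ times the $\mu_{k,p_{\xi'}}$-probability of the word. By (M1), the measure on its states is comparable, within $c_*$ and $C_*$, to $\Pi_k$ restricted to the pairs just considered whose newer member has age at least $l$.

For large $k$, the states that are not $\varepsilon$-near have $m_k$-measure at most $2\eta$. So do the states of age below any fixed bound. By \eqref{e.second} and \eqref{e.indep}, the total mass and the young mass of the new population satisfy
\begin{equation}\label{e.newmass}
c_*-C_*\eta\le\mathbf m'\le C_*,\qquad\upsilon'\le C_*\eta .
\end{equation}

\emph{Step 3: the new slow mass.} At each time, the new plane is a direct sum $U=U'\oplus V$. Here $U'$ is the older plane and $V$ is the line generated by the appended column. Form the limit $\bP$ of Section \ref{ss.limit} for the new population, recording $U'$ and $V$ as well. In the limit, $U'\subset U$ still has codimension one, although $V$ may lie inside $U'$.

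The event $\Gamma=\{U'\subset E(x),\ V\subset E(x)\}$ is invariant. The line $V$ lies in the image of the newer plane under a holonomy, which tends to the identity as the age grows. Apply \eqref{e.either} to the set of states at distance more than $\varepsilon'$ from $E$, and let $\varepsilon'\to0$. This gives
\begin{equation}\label{e.gamma}
\bP(\Gamma^c)\le C_*\sqrt\eta .
\end{equation}

Before taking the limit, one step of the cocycle changes $\log\sin\angle(V,U')$ by
\[
\Delta=g(x,U)-g(x,U')-g(x,V),
\]
with $g$ computed for $A_k$. The quantity $\log\sin\angle(V,U')$ is never positive, and at age $n_k$ it is at least $-O(n_k)$. So the sum of $\Delta$ over the old states of one life is at most $O(n_k)$. By \eqref{e.births},
\[
\int\Delta\,d\bP\le0 .
\]

Now consider the invariant event $\Gamma'=\Gamma\cap\{U\not\subset E(x)\}$. On $\Gamma'$ we have $U'\subset F(x)$, while $U\not\subset F(x)$ by Lemma \ref{l.limit}. The Birkhoff average of $g(x,U)-g(x,U')$ is the growth rate of $U/U'$, which equals $\lambda_1$ by \eqref{e.osel}. The Birkhoff average of $g(x,V)$ is at most $\lambda_E$. Elsewhere we use $|\Delta|\le3d\log K$. Hence
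\[
(\lambda_1-\lambda_E)\,\bP(\Gamma')\le3d\log K\,\big(b'+\bP(\Gamma^c)\big),
\]
where $b'=\bP\{U\subset E(x)\}$ is the new slow mass. On the other hand,
\[
\mathbf m'-\upsilon'\le\bP(\Gamma')+b'+\bP(\Gamma^c).
\]
With \eqref{e.newmass} and \eqref{e.gamma}, these two inequalities give $b'\ge c_*$ for all small $\eta$. Since $\upsilon'\le C_*\eta$, Corollary \ref{c.purify} yields $(\mathrm H_{j+1})$.
\end{proof}

\subsection{Conclusion of the proof}
It remains to derive $(\mathrm H_1)$ from \eqref{e.drop}.

Take $z\in\Sigma$ and a vector $e\notin E(z)$. By continuity there is $l$ such that $e$ stays away from $E(y)$ for all $y\in W(z)$ with $y_i=z_i$ for $i\le l$. The exact orbit of the constant section $e$ under the operators $L$ is a frame over $z^-$. Shifted by $l$ steps along $z$, it is a seed of dimension one over $p=(\sigma^lz)^-$, for all large $k$.

By Kingman's theorem, (M1) and the boundedness of the holonomies, there are integers $T_k\to\infty$ such that
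\[
\frac1{T_k}\int\log\norm{A_k^{T_k}}\,d\mu_{k,p}\le\lambda_1(A_k,\mu_k)+\frac1k .
\]
Give our single seed the weight $1/T_k$ and the constant lifetime $T_k$. This population has $\mathbf m=1$ and $\upsilon=0$. By \eqref{e.drop}, its limit satisfies
\[
\int g(x,U_0)\,d\bP\le\lambda'<\lambda_1 .
\]
If $b=0$, then $U_0\not\subset F(x)$ almost surely by Lemma \ref{l.limit}, and the integral equals $\lambda_1$ by \eqref{e.osel}. So $b>0$, and Corollary \ref{c.purify} gives $(\mathrm H_1)$.

By Proposition \ref{p.step}, $(\mathrm H_j)$ then holds for $j=\dim E+1$, which is impossible. This proves Theorem \ref{t.model}, and with it Theorem \ref{teoA}. \qed

\begin{remark}
The proof uses only finitely many derivatives, in two places. In Lemma \ref{l.limit}, a high order of differentiability plays the role of bunching along unstable manifolds. In Lemma \ref{l.frames}(a), one extra derivative lets us change the unstable manifold without losing any of the contraction rate $\nu$.
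\end{remark}

\section{Examples}

We now treat the two classes of systems for which no bunching hypothesis has to be made.

\subsection{Proof of Theorem \ref{teoB}}
Expanding maps are structurally stable and have Markov partitions with small pieces. Let $\Sigma$ be the two-sided shift of such a partition, and take a chart $B$ around each piece. As in Section \ref{ss.model}, work with a large power $f_k^N$. Let $t_k(x)$ be the coordinate of the point coded by $x^+$, and let $h_{k,x}$ be the corresponding inverse branch.

For $a_{k,x}$ take $\wedge^jA_k^N$ composed with this branch. For the derivative cocycle take $\wedge^j(Dh_{k,x})^{-1}$ instead. Conditions (M1), (M2) and the bounds involving $\alpha$, $\beta$ and $\rho$ are obtained as before.

None of these data depends on the symbols $x_i$ with $i<0$. So the left side of (M4) vanishes, and we may take $\nu$ as small as we like. Theorem \ref{t.model} shows that $\lambda_1+\dots+\lambda_j$ is continuous for every $j$. \qed

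\subsection{Proof of Theorem \ref{teoC}}
Replacing $f$ by $f^{-1}$ if necessary, we may assume that $\dim E^s=1$. The stable exponent is then $\int\log\norm{Df|E^s}\,d\mu$, which is continuous.

Let $u=\dim E^u$, and let $s_1\ge\dots\ge s_u$ be the singular values of $Df^n|E^u_x$. They grow exponentially in $n$, uniformly in $x$. Since $f$ preserves a volume, $\norm{Df^n|E^s_x}\le C(s_1\cdots s_u)^{-1}$. For $1\le j\le u$ and large $n$, the cocycle $A=\wedge^j(Df|E^u)$ therefore satisfies
\[
\norm{A^n(x)}\,\norm{A^n(x)^{-1}}\,\norm{Df^n|E^s_x}
\le C\,\frac{s_1\cdots s_j}{s_{u-j+1}\cdots s_u}\cdot\frac1{s_1\cdots s_u}
\le\frac{C}{s_u}<1 .
\]
So every exterior power of $Df|E^u$ is $s$-bunched.

The bundle $E^u$ need not be smooth. However, in the charts of Section \ref{ss.model} this cocycle is given by $a_{k,x}=\wedge^j(Dh_{k,x})^{-1}$. This map is smooth on $B$ and depends smoothly on the graphs, with the loss of one derivative. We estimated the differences of graphs in $C^{r+d+1}$, so the construction of the model applies without change. By Theorem \ref{t.model}, $\lambda_1+\dots+\lambda_j$ is continuous for every $j\le u$. \qed

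\end{document}
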